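\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\setlist{itemsep=0.25em,topsep=0.5em}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ddb}{\ii\,\partial\bar\partial}
\newcommand{\Euc}{\mathrm{Euc}}
\newcommand{\Sing}{\operatorname{Sing}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Local classification of chsc K\"ahler metrics\\
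with cone singularities along an arbitrary divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let \(D\) be any hypersurface in a ball \(B\subset\C^n\). Let \(g\) be a K\"ahler metric
of constant holomorphic sectional curvature (chsc) on \(B\setminus D\), with cone angles
less than \(2\pi\) at the smooth points of \(D\). Nothing is assumed at the singular
points. If the curvature is nonnegative, we prove that the associated pair is klt and
that \(g\) is given locally by an explicit formula in the radius of a weighted homogeneous
flat K\"ahler cone. In negative curvature this holds exactly when the pair is klt, and
\(g\) has a cusp exactly when the pair is log canonical but not klt. The bound \(2\pi\)
cannot be raised. We also find the normal form for every cone angle along a smooth
divisor, and for all angles outside \(2\pi\Z\) along a normal crossing divisor.
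\end{abstract}

\section{Introduction}\label{sec:intro}

Let \(D\) be a hypersurface through the centre \(0\) of a ball \(B\subset\C^n\), with
irreducible components \(D_j=\{s_j=0\}\), \(1\le j\le N\), and reduced equation
\(s=s_1\cdots s_N\). We write coordinates as \(z=(z^1,z')\) and use the letters \(a,b\)
for the indices of \(z'\). With \(\ell=-\log|z^1|^2\), the model metrics are
\[
  g_{(\beta)}=|z^1|^{2\beta-2}|dz^1|^2+|dz'|^2\quad(\beta>0),
  \qquad
  g_{(0)}=\frac{|dz^1|^2}{|z^1|^2\ell^2}+\frac{|dz'|^2}{\ell}.
\]

\begin{definition}\label{def:cone}
A K\"ahler metric \(g\) on \(B\setminus D\) has \emph{cone angle \(2\pi\beta_j\) along
\(D_j\)} if, near each smooth point of \(D\) lying on \(D_j\), there are coordinates in
which \(D=\{z^1=0\}\) and \(C^{-1}g_{(\beta_j)}\le g\le Cg_{(\beta_j)}\). The constant
\(C\) may depend on the point.
\end{definition}

Suppose that \(g\) has constant holomorphic sectional curvature (chsc), scaled to be
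\(2\sigma\) with \(\sigma\in\{1,0,-1\}\), and let \(\omega\) be its K\"ahler form. We
allow \(\beta_j=0\) only when \(\sigma=-1\). The corresponding space form \(X_\sigma\) is
\(\C P^n\), \(\C^n\) or the unit ball, with K\"ahler form
\[
  \omega_\sigma=\ddb\,\Phi_\sigma(|Z|^2),
  \qquad
  \Phi_{\pm1}(t)=\pm\log(1\pm t),\qquad \Phi_0(t)=t,
\]
in affine coordinates \(Z\). The angles determine a divisor and a measure,
\[
  \Delta=\sum_j(1-\beta_j)D_j,
  \qquad
  \mu=\prod_j|s_j|^{2\beta_j-2}\,dV_{\Euc}.
\]
The pair \((B,\Delta)\) is \emph{klt} at \(0\) if \(\mu\) has finite mass near \(0\). It
is \emph{log canonical} (lc) at \(0\) if, on some neighbourhood of \(0\), the measure
\(|s|^\varepsilon\mu\) has finite mass for every \(\varepsilon>0\).

\begin{definition}\label{def:radius}
Let \(w\) be holomorphic coordinates on a polydisc centred at \(0\). Given
\(\lambda_1,\dots,\lambda_n\ge0\), not all zero, put
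\(\tau\cdot w=(e^{\lambda_1\tau}w^1,\dots,e^{\lambda_n\tau}w^n)\) for \(\Re\tau\le0\).
A \emph{radius function with weights \(\lambda_i\)} is a continuous function \(r\ge0\)
on the polydisc such that
\[
  r(\tau\cdot w)=|e^\tau|\,r(w),
  \qquad
  \{r=0\}=\{w^i=0\text{ whenever }\lambda_i>0\}.
\]
We also require the maps \(w\mapsto\tau\cdot w\) to preserve \(D\).
\end{definition}

De Borbon \cite[Theorem~1.2]{dB26} classified the chsc metrics for which \(D\) is smooth
and \(0<\beta<1\). Our main theorem removes the smoothness of \(D\) and includes cusps.

\begin{theorem}[Local classification]\label{thm:main}
Let \(g\) be a chsc K\"ahler metric of curvature \(2\sigma\) on \(B\setminus D\), with
cone angle \(2\pi\beta_j\) along \(D_j\), where \(0\le\beta_j<1\).
\begin{enumerate}[label=\textup{(\roman*)}]
\item If \(\sigma\ge0\), then \((B,\Delta)\) is klt at \(0\).
\item The pair is klt at \(0\) if and only if \(g\) has a \emph{cone point} there. This
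means that there is a radius function \(r\), with all weights \(\lambda_i\ge1\), such
that off \(D\) the form \(\ddb\,r^2\) is a flat K\"ahler form and
\begin{equation}\label{eq:main-cone}
  \omega=\ddb\,\Phi_\sigma(r^2).
\end{equation}
In this case \(D\) is defined by a weighted homogeneous polynomial in \(w\).
\item The pair is lc but not klt at \(0\) if and only if \(g\) has a \emph{cusp} there.
This means that \(\sigma=-1\) and there is a radius function \(r<1\) such that off \(D\)
the form \(\ddb\log r^2\) is the pullback of a flat K\"ahler form on the local spaces of
orbits, and
\begin{equation}\label{eq:main-cusp}
  \omega=-\ddb\log(-\log r^2).
\end{equation}
\end{enumerate}
\end{theorem}

\begin{corollary}[Metric completion]\label{cor:polyhedral}
Let \(D\) be a hypersurface in a compact connected complex manifold \(M\), and let \(g\)
be a chsc K\"ahler metric on \(M\setminus D\) with cone angles in \((0,2\pi)\). If
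\(\sigma=-1\), assume that \((M,\Delta)\) is klt. Then the metric completion of
\((M\setminus D,g)\) is \(M\), with its usual topology. If \(\sigma=0\), the completion is
a polyhedral space.
\end{corollary}

When \(D\) has normal crossings the model is explicit, and large angles are allowed.

\begin{theorem}[Normal crossing divisors]\label{thm:snc}
Let \(D=\{z^1\cdots z^k=0\}\), and let \(g\) be a chsc K\"ahler metric of curvature
\(2\sigma\) on \(B\setminus D\), with cone angle \(2\pi\beta_i\ge0\) along
\(\{z^i=0\}\). The following formulas hold in suitable holomorphic coordinates \(w\)
centred at \(0\).
\begin{enumerate}[label=\textup{(\roman*)}]
\item If no \(\beta_i\) is an integer, then
\(\omega=\ddb\,\Phi_\sigma\bigl(\sum_{i\le k}|w^i|^{2\beta_i}+\sum_{i>k}|w^i|^2\bigr)\).
\item If \(k=1\) and \(\beta_1=m\) is a positive integer, then \(\omega\) is the pullback
of \(\omega_\sigma\) by
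\[
  w\longmapsto\bigl((w^1)^m+h(w'),\,w'\bigr),
\]
where \(h=O(|w'|^2)\) is holomorphic. Every such \(h\) occurs. For fixed \(m\ge2\), two of
these germs are holomorphically isometric if and only if the germs
\(\{Z^1=h(Z')\}\) are congruent in \(X_\sigma\).
\item If \(k=1\) and \(\beta_1=0\), then
\(\omega=-\ddb\log\bigl(-\log|w^1|^2-|w'|^2\bigr)\).
\end{enumerate}
\end{theorem}

\begin{remark}[Sharpness]
For no \(\varepsilon>0\) can the bound \(\beta_j<1\) in Theorem~\ref{thm:main} be
replaced by \(\beta_j<1+\varepsilon\), even if integers are excluded; see
Example~\ref{ex:angles}. Part (i) fails for \(\sigma=-1\), where even pairs that are not
lc occur; see Example~\ref{ex:nonlc}. For those pairs we prove only that the metric has
neither a cone point nor a cusp. We do not consider singular ambient spaces.
\end{remark}

\begin{remark}[Earlier work]
Away from \(D\) the classification is Bochner's \cite{Boc47}. The proof in \cite{dB26}
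uses logarithmic connections and a polyhomogeneous expansion, which is deduced there from
the regularity theory of the conical Monge--Amp\`ere equation. We use neither. That paper
also gives an example with \(\beta=2\) whose Levi--Civita connection is not logarithmic;
it is the case \(h=(w^2)^2\) of Theorem~\ref{thm:snc}(ii). Developing maps were used for
isolated singularities in dimension one by Feng--Shi--Xu \cite{FSX19}, who suggest
extending the method to divisors, and for removable singularities in codimension two by
Gong--Liu--Xu \cite{GLX20}. Jiang--Li \cite{JL26} estimate the metrics given by their
uniformization theorem near cusp and branch divisors.

The models \eqref{eq:main-cone} and \eqref{eq:main-cusp} appear in de~Borbon--Spotti
\cite[Section~4]{dBS19}, where they serve to \emph{define} chsc metrics on lc pairs.
Theorem~\ref{thm:main} shows that they are forced by the behaviour at the smooth points
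of \(D\). For metrics assumed to be polyhedral, the Euler vector field was linearised by
Panov \cite{Pan09} when \(n=2\) and by de~Borbon--Panov \cite{dBP21} in general.
Conversely, \cite{dBP21,dBP25} prove that flat metrics are polyhedral when \(D\) is
locally a hyperplane arrangement, starting from a suitable logarithmic connection and
assuming the klt inequalities; \cite{dBP21} also allows large angles. Shen \cite{She21}
shows that the metrics of Couwenberg--Heckman--Looijenga \cite{CHL05} define
cone-manifolds. Corollary~\ref{cor:polyhedral} shows that, on a compact manifold and for
angles below \(2\pi\), the polyhedrality condition in the definition of a polyhedral
K\"ahler metric in \cite{dBP25} is automatic, whatever the divisor.
\end{remark}

\subsection*{Outline}

Section~\ref{sec:developing} describes the developing map near a normal crossing divisor,
and Section~\ref{sec:snc} deduces Theorem~\ref{thm:snc}. The main estimate is in
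Section~\ref{sec:jets}. We show that the Hermitian form on first jets introduced in
\cite{dB25} gives plurisubharmonic (psh) functions. These extend across \(\Sing D\) and
bound \(g\) from below. In Section~\ref{sec:fixed} we pass to a log resolution and find a
fixed point of the local holonomy, either in \(X_\sigma\) or at infinity. This point
defines a holomorphic vector field, which Section~\ref{sec:proof} linearises to prove
Theorem~\ref{thm:main}. Section~\ref{sec:examples} contains the two examples.

Throughout, \(C\) is a positive constant that may change, and \(f_1\asymp f_2\) means
\(C^{-1}f_2\le f_1\le Cf_2\).

\section{The developing map near a normal crossing divisor}\label{sec:developing}

A chsc metric has a \emph{developing map} \(F\): a multivalued holomorphic local isometry
to \(X_\sigma\), unique up to composition with an isometry of \(X_\sigma\); see
\cite[Section~2]{GLX20}. Its monodromy is the \emph{holonomy}.

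We use some standard facts about \(X_{-1}\) \cite{Gol99}. It is isometric to the Siegel
domain \(\{\rho<0\}\), where
\[
  \rho=2\Re Z^1+|Z'|^2,\qquad \omega_{-1}=-\ddb\log(-\rho).
\]
The function \(\log(-\rho)\) has gradient of constant length. An isometry fixing the
boundary point \(\infty\) multiplies \(\rho\) by a positive constant, and every positive
constant occurs. The isometries preserving \(\rho\) act on \(Z'\) by unitary affine maps,
and every such map occurs. An isometry with no fixed point in \(X_{-1}\), whose
displacement function has infimum zero, fixes exactly one boundary point.

Let \(U\subset\C^n\) be a small polydisc centred at \(0\), and put
\[
  U^*=U\setminus\{z^1\cdots z^k=0\},\qquad \ell_i=-\log|z^i|^2 .
\]
A multivalued function on \(U^*\) is \emph{admissible} if it equals
\((z^1)^{a_1}\cdots(z^k)^{a_k}f\), with \(0\le a_i<1\) and \(f\) holomorphic on \(U\). Its
modulus is then continuous on \(U\). Its derivative in \(z^i\) is
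\(O(|z^i|^{\varepsilon-1})\) for some \(\varepsilon>0\) when \(i\le k\), and is locally
bounded when \(i>k\).

\begin{lemma}\label{lem:extension}
\begin{enumerate}[label=\textup{(\roman*)}]
\item A bounded multivalued holomorphic function on \(U^*\), whose monodromy is
multiplication by constants of modulus one, is admissible.
\item A pluriharmonic function \(v\le C(1+\sum\ell_i)\) on \(U^*\) equals
\(\sum\nu_i\log|z^i|^2+h\), with \(\nu_i\in\R\) and \(h\) pluriharmonic on \(U\).
\item Let \(G\) be a multivalued holomorphic map from \(U^*\) to \(\C^m\), equivariant for
a unitary affine action of \(\pi_1(U^*)\). Suppose that \(\ddb|G|^2\) has locally finite
mass in \(U\). Then the components of \(G\) become admissible after a unitary affine
change of coordinates in \(\C^m\).
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose \(a_i\in[0,1)\) so that the quotient by \(\prod(z^i)^{a_i}\) is single-valued.
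The quotient is \(O(\prod|z^i|^{-a_i})\), so its Laurent series has no negative terms.

(ii) For suitable \(\nu_i\) we have \(v-\sum\nu_i\log|z^i|^2=2\Re f\) with \(f\)
holomorphic on \(U^*\). The bound makes \(e^f\) meromorphic on \(U\), hence a monomial
times a unit. The monomial is trivial because \(f\) is single-valued.

(iii) The group is abelian, so we can diagonalise the linear parts. On each coordinate
line the action then has a fixed point, which we move to \(0\), or consists of
translations. Thus each component has the form
\[
  G^j=\sum_{i\le k}b_i\log z^i
     +\sum_{\alpha\in a+\Z^k}c_\alpha(z^{k+1},\dots,z^n)\,z^\alpha ,
\]
where \(a\in[0,1)^k\), and \(b=0\) unless \(a=0\). The terms of \(\partial_iG^j\) are
orthogonal on the tori \(\{|z^1|=t_1,\dots,|z^k|=t_k\}\). Since \(\partial_iG^j\) is
locally square integrable, \(b_i=0\), and \(c_\alpha=0\) whenever \(\alpha_i<0\).
\end{proof}

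\begin{proposition}[Two types of developing map]\label{prop:types}
Let \(g\) be a chsc metric of curvature \(2\sigma\) on \(U^*\). If \(\sigma\ge0\), assume
that \(\omega\) has a bounded potential on \(U^*\). After shrinking \(U\), there is a
developing map \(F\) of one of the following types.
\begin{enumerate}
\item[\textup{(E)}] \(F\) takes values in the affine chart, has admissible components, and
tends to \(0\) at the origin. We put \(\phi=\Phi_\sigma(|F|^2)\) and \(c_i=0\).
\item[\textup{(P)}] \(\sigma=-1\) and \(F=(F^1,F')\) takes values in the Siegel domain.
The components of \(F'\) are admissible, and \(F^1=\sum_{i\le k}c_i\log z^i+f\), with
\(f\) holomorphic on \(U\) and \(c_i\ge0\) not all zero. We put
\(\phi=-\log(-\rho\circ F)\).
\end{enumerate}
In both cases \(\phi\colon U\to[-\infty,\infty)\) is continuous and psh, and on \(U^*\)
\begin{equation}\label{eq:phi}
  \ddb\phi=\omega,\qquad
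  \phi=-\log\Bigl(1+\sum c_i\ell_i\Bigr)+O(1),\qquad
  |\partial\phi|_g\le C,
\end{equation}
\begin{equation}\label{eq:jacobian}
  \omega^n\asymp e^{-(n+1)\sigma\phi}\,|\det dF|^2\,dV_{\Euc}.
\end{equation}
The holonomy around \(\{z^i=0\}\) has a fixed point in \(X_\sigma\) if \(c_i=0\). If
\(c_i>0\), its only fixed point in the closure of \(X_{-1}\) is \(\infty\).
\end{proposition}

\begin{proof}
Let \(T_1,\dots,T_k\) be the commuting holonomies around the coordinate hyperplanes. To
obtain type (E) it is enough to find \(F\) with admissible components whose limit \(P\) at
the origin lies in \(X_\sigma\). Indeed, the holonomy fixes \(P\). We move \(P\) to \(0\),
diagonalise the holonomy, which is now unitary, and apply Lemma~\ref{lem:extension}(i).

If \(\sigma=0\), the bounded potential extends to a psh function on \(U\). So \(\omega\)
has locally finite mass and Lemma~\ref{lem:extension}(iii) applies.

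If \(\sigma=1\) and \(\varphi\) is the bounded potential, then \(F\) has local holomorphic
lifts \(u\) to \(\C^{n+1}\) with \(|u|^2=e^\varphi\), unique up to constant phases. They
continue to a multivalued lift with monodromy in \(U(n+1)\), which we diagonalise. By
Lemma~\ref{lem:extension}(i) the components of \(u\) are admissible. Since \(|u|\) is
bounded below, one of them is holomorphic and nonzero at the origin. We divide by it.

Let \(\sigma=-1\), and suppose first that every \(T_i\) has a fixed point. The fixed sets
are convex and the \(T_i\) commute, so there is a common fixed point. Taking it as the
centre of the ball, we get admissible components from Lemma~\ref{lem:extension}(i). The
maximum principle for the psh function \(|F|^2\) gives \(|P|<1\).

Suppose now that \(T_1\) has no fixed point. Small loops in a punctured disc are short for
the Poincar\'e metric, so by the Schwarz lemma the displacement of each \(T_i\) has
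infimum zero. Hence \(T_1\) fixes a unique boundary point, which we take to be \(\infty\).
Every \(T_i\) fixes \(\infty\) as well, and it preserves \(\rho\) because
\(\log(-\rho)\) is Lipschitz. Thus \(\rho\circ F\) is a single-valued negative psh
function on \(U^*\). It extends to \(U\), so \(\ddb|F'|^2=\ddb(\rho\circ F)\) has locally
finite mass. By Lemma~\ref{lem:extension}(iii) we may assume that the components of \(F'\)
are admissible. Then \(2\Re F^1=\rho\circ F-|F'|^2\) is single-valued, pluriharmonic and
negative. Lemma~\ref{lem:extension}(ii) gives \(F^1=\sum c_i\log z^i+f\) with
\(c_i\ge0\). So \(T_i(Z^1,Z')=(Z^1+2\pi\ii c_i,A_iZ')\) with \(A_i\) unitary. This proves
the assertion on fixed points and shows that \(c_1>0\).

The remaining assertions follow from the formulas for \(F\) and \(\omega_\sigma\). In
particular, \(|\partial\phi|_g\) equals \(|F|\) in type (E) and \(1\) in type (P).
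\end{proof}

\section{Proof of the classification for normal crossing divisors}\label{sec:snc}

\subsection{Smooth divisors}

\begin{lemma}\label{lem:smooth-type}
Let \(k=1\), and let \(g\asymp g_{(\beta)}\) be a chsc metric on \(U^*\). Near the origin
it has a developing map of type \textup{(E)} if \(\beta>0\), and of type \textup{(P)} if
\(\beta=0\).
\end{lemma}

\begin{proof}
Let \(\beta>0\). In the universal cover of \(U^*\), the diameter of the region
\(\{|z|<\varepsilon,\ |\arg z^1|<2\pi\}\) tends to zero with \(\varepsilon\). Its images
under a developing map therefore shrink to a point \(P\in X_\sigma\). Each region contains
two points related by the generating deck transformation, so the holonomy fixes \(P\).
Move \(P\) to \(0\), diagonalise, and apply Lemma~\ref{lem:extension}(i).

If \(\beta=0\), then \(\sigma=-1\) and Proposition~\ref{prop:types} applies. Radial paths
to \(\{z^1=0\}\) have infinite length, which excludes type (E).
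\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:snc} when \(k=1\)]
Let \(\beta=\beta_1>0\), and write \(F^j=(z^1)^{a_j}f_j\) as in
Lemma~\ref{lem:smooth-type}. Since \(g\asymp g_{(\beta)}\), the matrix with columns
\[
  (z^1)^{1-\beta}\partial_1F,\quad \partial_2F,\quad\dots,\quad \partial_nF
\]
is bounded and has bounded inverse. If \(a_j\ne0\), then \(\partial_bF^j\to0\) as
\(z^1\to0\). Hence at most one \(a_j\) is nonzero. Moreover
\(|\det dF|\asymp|z^1|^{\beta-1}\), while \(\det dF\) is \((z^1)^{\sum a_j}\) times a
meromorphic function. So \(\sum a_j\equiv\beta\) modulo \(\Z\).

Suppose that \(\beta\notin\Z\). After reordering, \(a_1\ne0\) and \(F'\) is holomorphic.
The bound \(\partial_1F^1=O(|z^1|^{\beta-1})\) gives \(F^1=(z^1)^\beta v\) with \(v\)
holomorphic. Then
\[
  (z^1)^{1-\beta}\det dF=\beta v\det(\partial_bF^a)+O(|z^1|),
\]
so \(v\) and \(\det(\partial_bF^a)\) are nonzero at the origin. The functions
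\(w^1=z^1v^{1/\beta}\) and \(w^a=F^a\) are coordinates, and \(F=((w^1)^\beta,w')\).

Suppose that \(\beta=m\in\Z\). Then \(F\) is holomorphic and \(F|_D\) is an immersion.
After a unitary transformation, \(F(D)=\{Z^1=h(Z')\}\) with \(h=O(|Z'|^2)\). Put
\(w'=F'\), so that \((z^1,w')\) are coordinates. The function \(F^1-h(w')\) vanishes on
\(D\), and its \(z^1\)-derivative is the Jacobian of \(F\) in these coordinates. It
therefore equals \((z^1)^mv\) with \(v(0)\ne0\). Take \(w^1=z^1v^{1/m}\).

Conversely, for every \(h\) the pullback metric is comparable to
\(|m(w^1)^{m-1}dw^1+dh|^2+|dw'|^2\), hence to \(g_{(m)}\). For \(m\ge2\), the germ of \(g\)
determines \(F\) up to isometry, and so determines the set \(F(D)\) of critical values up
to congruence. That set in turn determines \(F\) up to a change of coordinates, as the
\(m\)-fold cyclic cover branched along it.

Finally let \(\beta=0\), so that \(F\) has type (P), with \(F^a=(z^1)^{a_a}f_a\). Comparing
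\eqref{eq:jacobian} with the volume form of \(g_{(0)}\) gives \(|z^1\det dF|\asymp1\). But
\(z^1\det dF\) is \((z^1)^{\sum a_a}\) times a holomorphic function. Hence \(F'\) is
holomorphic, and on \(D\) we have \(z^1\det dF=c_1\det(\partial_bF^a)\ne0\). With
\(w'=c_1^{-1/2}(F'-F'(0))\) we can write
\[
  \rho\circ F=c_1\bigl(\log|z^1|^2+2\Re f_0+|w'|^2\bigr)
\]
for a holomorphic function \(f_0\). Take \(w^1=z^1e^{f_0}\).
\end{proof}

\subsection{Crossings}

\begin{proof}[Proof of Theorem~\ref{thm:snc}(i)]
Write \(F=[u_0:\dots:u_n]\), choosing the lift \(u\) as follows. By the case \(k=1\),
each holonomy \(T_i\) has a fixed point. If \(\sigma\le0\), we put a common fixed point at
\(0\), and set \(u=(1,F)\) and \(\varphi=\Phi_\sigma(|F|^2)\). If \(\sigma=1\), we use the
potential \(\varphi=-\frac1{n+1}\log(\omega^n/\mu)\) and a lift with
\(|u|^2=e^\varphi\). In all cases we may assume that \(u\) has diagonal unitary monodromy.
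Moreover \(\varphi\) is bounded near each smooth point of \(D\), and
\[
  |u_0|^2+\sigma\bigl(|u_1|^2+\dots+|u_n|^2\bigr)=e^{\sigma\varphi}.
\]

Near a smooth point of \(D\) on \(\{z^i=0\}\), the case \(k=1\) gives coordinates \(x\)
with
\begin{equation}\label{eq:local-lift}
  u=v\cdot A\,\bigl(1,(x^1)^{\beta_i},x^2,\dots,x^n\bigr).
\end{equation}
Here \(A\) is a constant invertible matrix preserving the Hermitian form above, and \(v\)
is a nowhere zero multivalued holomorphic function. The function \(\log|v|\) is
single-valued, bounded and pluriharmonic, so \(v\) extends to a holomorphic unit. Hence
the monodromy around \(\{z^i=0\}\) changes exactly one component \(u_{j(i)}\). This
component is \((z^i)^{\beta_i}\) times a holomorphic function near the point, and the
other components are holomorphic there. By Hartogs' theorem,
\[
  u_j=f_j\prod_{i\,:\,j(i)=j}(z^i)^{\beta_i}
\]
with \(f_j\) holomorphic near \(0\). Put \(f=(f_0,\dots,f_n)\).

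By \eqref{eq:local-lift}, the single-valued function
\[
  W=\prod_{i\le k}(z^i)^{-\beta_i}\cdot
  \det\bigl(u,\ z^1\partial_1u,\dots,z^k\partial_ku,\ \partial_{k+1}u,\dots,\partial_nu\bigr)
\]
is holomorphic and nowhere zero outside \(\Sing D\). It is therefore a unit. Divide each
row by its monomial. If \(e_0,\dots,e_n\) is the standard basis, we obtain
\[
  W(0)=\det\bigl(f,\ \beta_1f_{j(1)}e_{j(1)},\dots,\beta_kf_{j(k)}e_{j(k)},\
        \partial_{k+1}f,\dots,\partial_nf\bigr)(0)\ne0 .
\]
So the indices \(j(i)\) are distinct and \(f_{j(i)}(0)\ne0\). When \(\sigma\le0\) none of
them is \(0\), so in all cases we may reorder to get \(j(i)=i\). The nonvanishing of the
remaining minor says that \([u_0:u_{k+1}:\dots:u_n]\) is a local biholomorphism in the
variables \(z^{k+1},\dots,z^n\).

The limit of \(F\) at the origin lies in \(X_\sigma\); for \(\sigma=-1\) this follows from
the maximum principle. We move it to \(0\) by an isometry involving only
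\(u_0,u_{k+1},\dots,u_n\). Then \(w^i=z^i(f_i/u_0)^{1/\beta_i}\) for \(i\le k\) and
\(w^i=u_i/u_0\) for \(i>k\) are coordinates centred at \(0\), in which
\(F=\bigl((w^1)^{\beta_1},\dots,(w^k)^{\beta_k},w^{k+1},\dots,w^n\bigr)\).
\end{proof}

\section{A lower bound for the metric}\label{sec:jets}

Until the end of Section~\ref{sec:proof}, \(g\) is as in Theorem~\ref{thm:main}, and we
shrink \(B\) when convenient. We use two extension theorems across an analytic set \(S\)
of codimension at least two. A psh function on \(B\setminus S\) extends to a psh function
on \(B\) \cite{GR56}. A closed positive \((1,1)\)-current on \(B\setminus S\) extends to
such a current on \(B\) \cite{Har74}.

\begin{lemma}\label{lem:potential}
There is a psh function \(\varphi\) on \(B\), with \(\omega=\ddb\varphi\) off \(D\), which
near each smooth point of \(D\) differs from the function \(\phi\) of
Proposition~\ref{prop:types} by a pluriharmonic function. Moreover
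\begin{equation}\label{eq:volume}
  \omega^n\asymp e^{-(n+1)\sigma\varphi}\,\mu .
\end{equation}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:smooth-type} provides \(\phi\) near each smooth point. On overlaps, two
such functions differ by a bounded function that is pluriharmonic off \(D\), hence across
\(D\). They thus extend \(\omega\) to a closed positive current on \(B\setminus\Sing D\).
Extend this current to \(B\), and let \(\varphi\) be a potential.

The Ricci form of \(g\) is \((n+1)\sigma\omega\), so
\(\log(\omega^n/\mu)+(n+1)\sigma\varphi\) is pluriharmonic off \(D\). By
Definition~\ref{def:cone} and \eqref{eq:phi} it is bounded near each smooth point of
\(D\). It therefore extends to a pluriharmonic function on \(B\).
\end{proof}

For a holomorphic function \(f\) on \(B\), define on \(B\setminus D\)
\[
  \Psi_f=e^{-\sigma\varphi}\bigl(|df-\sigma f\,\partial\varphi|_g^2+\sigma|f|^2\bigr).
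\]
When \(\sigma\ne0\), the function \(\sigma\Psi_f\) is the squared norm of the first jet of
\(f\) for the Hermitian form of \cite{dB25}. When \(\sigma=0\) we also set
\(\Psi_*=|\partial\varphi|_g^2-\varphi\).

\begin{lemma}\label{lem:psh}
The functions \(\Psi_f\) and \(\Psi_*\) are psh on \(B\setminus D\).
\end{lemma}

\begin{proof}
Use a branch of the developing map as local coordinates \(Z\). Then
\(\varphi=\Phi_\sigma(|Z|^2)+H+\bar H\) with \(H\) holomorphic. For \(p\in\C^n\) write
\(Z\cdot p=\sum Z^ip_i\), and put \(\Lambda=1+\sigma|Z|^2\). A \((1,0)\)-form with
components \(\alpha_i\) has
\[
  |\alpha|_g^2=\Lambda\bigl(|\alpha|^2+\sigma|Z\cdot\alpha|^2\bigr),
\]
and \(\partial\,\Phi_\sigma(|Z|^2)\) has components \(\bar Z^i/\Lambda\). Let
\(G=fe^{-\sigma H}\) and \(p_i=\partial G/\partial Z^i\). With
\(\alpha=p-\sigma G\bar Z/\Lambda\), we get
\[
  \Psi_f=|\alpha|^2+\sigma|Z\cdot\alpha|^2+\frac{\sigma|G|^2}{\Lambda}
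        =|p|^2+\sigma\,|G-Z\cdot p|^2 .
\]
This is psh if \(\sigma\ge0\). If \(\sigma=-1\), note that
\(d(G-Z\cdot p)=-Z\cdot dp\). The Levi form of \(\Psi_f\) on a vector \(v\) is therefore
\(|dp(v)|^2-|Z\cdot dp(v)|^2\), which is nonnegative because \(|Z|<1\).

Finally, if \(\sigma=0\) and \(q_i=\partial H/\partial Z^i\), then
\(\Psi_*=|q|^2+2\Re(Z\cdot q-H)\), which is psh.
\end{proof}

\begin{proposition}[Lower bound]\label{prop:lower}
After shrinking \(B\), on all of \(B\setminus D\) we have
\begin{equation}\label{eq:lower}
  g\ge C^{-1}e^{\varphi}g_{\Euc},
  \qquad
  |\partial\varphi|_g^2\le Ce^{-\varphi}.
\end{equation}
If \(\sigma\ge0\), then \(\varphi\) is bounded.
\end{proposition}

\begin{proof}
These assertions hold near each smooth point of \(D\). Indeed, if \(0<\beta_j<1\), then
\(\varphi\) is bounded there and \(g\ge C^{-1}g_{\Euc}\). If \(\beta_j=0\), then
\(e^\varphi\asymp\ell^{-1}\) and \(g\ge C^{-1}\ell^{-1}g_{\Euc}\). The gradient bound then
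follows from \eqref{eq:phi} and Lemma~\ref{lem:potential}.

Consequently \(\Psi_f\) and \(\Psi_*\) are bounded above near each smooth point of \(D\).
By Lemma~\ref{lem:psh} they extend as psh functions to \(B\setminus\Sing D\), and then to
\(B\). On a smaller ball, \(\Psi_1,\Psi_{z^1},\dots,\Psi_{z^n}\), \(\Psi_*\) and
\(\varphi\) are thus bounded above. Using \(\Psi_1\) for \(\sigma=\pm1\) and \(\Psi_*\)
for \(\sigma=0\), we find
\[
  e^{-\varphi}\bigl(|\partial\varphi|_g^2+1\bigr)\le C,
  \qquad
  |\partial\varphi|_g^2-\varphi\le C,
  \qquad
  e^{\varphi}\bigl(|\partial\varphi|_g^2-1\bigr)\le C
\]
for \(\sigma=1,0,-1\) respectively. This gives the gradient bound, and a lower bound for
\(\varphi\) when \(\sigma\ge0\). The bound on \(\Psi_{z^i}\) now gives
\(|dz^i|_g^2\le Ce^{-\varphi}\), which is the first inequality in \eqref{eq:lower}.
\end{proof}

\section{The holonomy has a fixed point}\label{sec:fixed}

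Take a log resolution \(\pi\colon Y\to B\) \cite{BM97}. It is a finite composition of
blow-ups with smooth centres and an isomorphism over \(B\setminus D\). The set
\(\pi^{-1}(D)\) is a simple normal crossing divisor with finitely many components \(E\),
and we arrange that \(K=\pi^{-1}(0)\) is a union of components. We write \(z_E\) for a
local equation of \(E\), and \(\ell_E=-\log|z_E|^2\).

By Proposition~\ref{prop:lower}, we may apply Proposition~\ref{prop:types} to \(\pi^*g\)
at every point of \(\pi^{-1}(D)\). This gives a chart \(U\) centred at the point, a
developing map \(F_U\), a potential \(\phi_U\) and constants \(c_E\). The vanishing of
\(c_E\) is a property of the holonomy around \(E\), so it does not depend on the chart.
By \eqref{eq:phi} and Lemma~\ref{lem:extension}(ii),
\begin{equation}\label{eq:decomposition}
  \pi^*\varphi=\phi_U+\sum_E\nu_E\log|z_E|^2+h_U,
\end{equation}
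with \(h_U\) pluriharmonic on \(U\). This identity of psh functions holds at every point
of \(U\). The number \(\nu_E\ge0\) is the generic Lelong number of \(\pi^*\varphi\) along
\(E\). It vanishes if \(E\) is not exceptional, by Lemma~\ref{lem:potential}. It also
vanishes if \(\sigma\ge0\), since \(\varphi\) is then bounded.

\subsection{The potential has no logarithmic poles}

\begin{proposition}\label{prop:no-poles}
Let \(\sigma=-1\), and suppose that \(|s|^\varepsilon\mu\) has finite mass on \(B\) for
every \(\varepsilon>0\). Then \(\nu_E=0\) for every \(E\).
\end{proposition}

The choice of component in the proof is the tie-breaking device familiar from birational
geometry.

\begin{proof}
Since \(\pi\) is a composition of blow-ups, there are numbers \(b_E>0\) and a function
\(\psi\) on \(Y\setminus\pi^{-1}(D)\) with two properties: the difference
\(\psi-\sum b_E\log|z_E|^2\) is smooth in every chart, and \(\ddb\psi\) extends to a
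K\"ahler form \(\kappa\) on \(Y\). As we work over a relatively compact ball, the \(b_E\)
may be perturbed.

Suppose that some \(\nu_E\) is positive. After a perturbation, \(\nu_E/b_E\) attains its
maximum \(\theta>0\) at a single component \(E_0\), which is exceptional. Let
\(E_0^\circ\) be the complement in \(E_0\) of the other components. In a chart centred on
\(E_0\),
\begin{equation}\label{eq:difference}
  \pi^*\varphi-\theta\psi
  =\phi_U+\sum_{E\ne E_0}(\theta b_E-\nu_E)\,\ell_E+(\text{smooth}),
\end{equation}
and all the coefficients \(\theta b_E-\nu_E\) are positive.

We define a function \(Q\) on \(E_0^\circ\). If \(c_{E_0}=0\), let \(Q\) be the
restriction of \eqref{eq:difference}. If \(c_{E_0}>0\), first add \(\log(-\log\|s_0\|^2)\),
where \(s_0\) is a section defining \(E_0\) and the norm is smooth, and then take the
limit along \(E_0^\circ\). This replaces \(\phi_U\) by the constant \(-\log c_{E_0}\). In
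both cases \(Q\) is smooth and, by \eqref{eq:phi}, tends to \(+\infty\) at
\(E_0\setminus E_0^\circ\). On \(E_0^\circ\) we have
\[
  \ddb Q=\eta-\theta\kappa .
\]
In the second case \(\eta=0\). In the first case \(\eta=F_0^*\omega_\sigma\) locally,
where \(F_0\) is the restriction to \(E_0\) of a developing map of type (E). The nonzero
components of \(F_0\) are restrictions of single-valued components of \(F_U\).

By Sard's theorem, some fibre of \(E_0\to\pi(E_0)\) meets \(E_0^\circ\) and lies over a
smooth point of \(\pi(E_0)\) that is a regular value. This fibre is a compact manifold of
positive dimension. On it \(Q\) attains a minimum, at a point \(y\in E_0^\circ\). Then
\(\eta\ge\theta\kappa>0\) on the tangent space of the fibre at \(y\), which is the kernel
of \(d(\pi|_{E_0})\). Hence \(c_{E_0}=0\), and \((\pi,F_0)\) is an immersion of \(E_0\) at
\(y\).

Take \(U\) centred at \(y\) and put \(\nu=\nu_{E_0}\). Absorbing \(h_U\), choose an
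equation \(t\) of \(E_0\) with \(\pi^*\varphi=\phi_U+\nu\log|t|^2\). Complete \(t\) to
coordinates \((t,\chi_2,\dots,\chi_n)\), taking each \(\chi_a\) among the functions
\(z^i\circ\pi\) and the single-valued components of \(F_U\). The differentials of the
latter have bounded \(g\)-norm, and \(e^{\pi^*\varphi}\asymp|t|^{2\nu}\). So
\eqref{eq:phi} and \eqref{eq:lower} give
\[
  |dt/t|_g^2\le C|t|^{-2\nu},
  \qquad
  |d\chi_a|_g^2\le C|t|^{-2\nu}.
\]
Hadamard's inequality for the dual metric yields
\(\pi^*\omega^n\ge C^{-1}|t|^{2n\nu-2}dV\), where \(dV\) is a smooth volume form on \(Y\).
By \eqref{eq:volume},
\[
  \pi^*\mu\asymp|t|^{-2(n+1)\nu}\,\pi^*\omega^n\ge C^{-1}|t|^{-2-2\nu}\,dV .
\]
Thus \(|s|^\varepsilon\mu\) has infinite mass for small \(\varepsilon\), a contradiction.
\end{proof}

\subsection{The radius function}

\begin{proposition}\label{prop:radius}
Suppose that \(\nu_E=0\) for every \(E\). After shrinking \(B\), there is a continuous
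function \(r\colon B\to[0,1)\), with \(r(0)=0\), for which the following holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If \(\varphi(0)>-\infty\), then \(\varphi\) is bounded and the pair is klt at \(0\).
Locally off \(D\), we have \(r=|F|\) for a holomorphic local isometry \(F\) to the affine
chart of \(X_\sigma\).
\item If \(\varphi(0)=-\infty\), then \(\sigma=-1\) and the pair is lc at \(0\). Locally
off \(D\), we have \(\log r^2=\rho\circ F\) for a holomorphic local isometry \(F\) to the
Siegel domain. Moreover \(e^{-\varphi}\asymp|\log r|\), and
\(\pi^*r\asymp\prod|z_E|^{c_E}\) in suitable charts covering \(K\).
\end{enumerate}
\end{proposition}

\begin{proof}
Consider charts \(U\) centred at points of \(K\). By \eqref{eq:decomposition},
\(\pi^*\varphi=\phi_U+h_U\). So \(\pi^*\varphi\) is continuous with values in
\([-\infty,\infty)\), and the same holds for \(\varphi\) near \(0\) because \(\pi\) is
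proper. By \eqref{eq:jacobian} and \eqref{eq:volume},
\begin{equation}\label{eq:mu-jacobian}
  \pi^*\mu\asymp|\det dF_U|^2\,dV .
\end{equation}
We shall glue functions or forms whose germs agree at the points of \(K\). Since \(K\) is
compact they glue on a neighbourhood of \(K\), and such a neighbourhood contains the
preimage of a ball.

(a) All the charts have type (E). The set \(K\cap U\) is a union of coordinate hyperplanes.
On each of them \(\phi_U=\varphi(0)-h_U\) is pluriharmonic, nonnegative, and zero at the
centre of \(U\). It therefore vanishes identically, so \(|F_U|=0\) on \(K\cap U\).

Let \(y\in K\cap U\cap U'\). Near \(y\), branches of \(F_U\) and \(F_{U'}\) differ by an
isometry of \(X_\sigma\). Both tend to \(0\) at \(y\), so the isometry fixes \(0\), and
\(|F_U|=|F_{U'}|\) near \(y\). These functions glue to a continuous function \(r\). The
difference \(\Phi_\sigma(r^2)-\pi^*\varphi\) is pluriharmonic, hence constant on the
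fibres of \(\pi\), which are compact and connected. Thus \(r\) descends to \(B\).
Admissibility gives \(\det dF_U=O(\prod|z_E|^{\varepsilon-1})\) for some
\(\varepsilon>0\), so the pair is klt by \eqref{eq:mu-jacobian}.

(b) All the charts have type (P). A point \(y\in K\cap U\cap U'\) has
\(\phi_U(y)=-\infty\), so it lies on a component with \(c_E>0\). For both \(F_U\) and
\(F_{U'}\), the holonomy around this component has \(\infty\) as its only fixed point. The
isometry relating the two maps near \(y\) therefore fixes \(\infty\), and multiplies
\(\rho\) by a constant. Hence \(h_U-h_{U'}\) is constant near \(y\), and the forms
\(\partial h_U\) glue to a closed holomorphic \(1\)-form.

The map \(\pi\) is an isomorphism outside a subset of \(B\) of codimension at least two.
So this form descends to \(B\), where it equals \(\partial h\) for a real pluriharmonic
function \(h\). Define \(r\) by \(\log r^2=-e^{h-\varphi}\). In each chart,
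\(\pi^*\log r^2\) is a positive constant multiple of \(\rho\circ F_U\), and we make the
constant \(1\) by composing \(F_U\) with an isometry. This gives the asserted descriptions
of \(r\). Finally \(\det dF_U=O(\prod|z_E|^{-1})\), so the pair is lc by
\eqref{eq:mu-jacobian}.
\end{proof}

\section{Proof of the classification for an arbitrary divisor}\label{sec:proof}

\subsection{The Euler vector field}

\begin{proposition}\label{prop:euler}
The function \(r\) of Proposition~\ref{prop:radius} is a radius function in suitable
coordinates. In case \textup{(a)} the metric has a cone point at \(0\). In case
\textup{(b)} it has a cusp at \(0\), and the pair is not klt.
\end{proposition}

\begin{proof}
Define a holomorphic vector field \(\xi\) on \(B\setminus D\) by pulling back
\(\sum Z^i\partial_{Z^i}\) in case (a), and \(\partial_{Z^1}\) in case (b), by the local
isometries \(F\). It is single-valued because \(r\) determines it. In case (a) it is the
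\((1,0)\)-gradient of \(r^2\) for the flat metric \(\ddb\,r^2\). In case (b) it is the
vector in the kernel of \(\ddb\log r^2\) with \(\xi\log r^2=1\). In both cases
\(\xi r^2=r^2\).

\emph{Extension of \(\xi\).} In case (a) we have \(|\xi|_g\le Cr\), so \eqref{eq:lower}
gives \(|\xi|_{\Euc}\le Cr\). In case (b) we have \(|\xi|_g=|\log r^2|^{-1}\), so
\eqref{eq:lower} gives \(|\xi|_{\Euc}^2\le C|\log r|^{-1}\). Thus \(\xi\) extends
holomorphically to \(B\) and vanishes on \(\{r=0\}\). In case (b) the components of
\(\xi\), pulled back to \(Y\), are then divisible by every \(z_E\) with \(c_E>0\). So in
both cases there is \(\delta>0\) with
\begin{equation}\label{eq:xi-small}
  |\xi|_{\Euc}\le Cr^\delta .
\end{equation}
Since \(\beta_j<1\), the norm \(|ds_j|_g\) tends to zero at the smooth points of \(D\) on
\(D_j\). As \(|\xi|_g\) is bounded, \(\xi s_j\) vanishes on \(D_j\). Hence the complex
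flow \(\gamma_\tau\) of \(\xi\) preserves \(D\) and its complement. It satisfies
\begin{equation}\label{eq:flow}
  r\circ\gamma_\tau=|e^\tau|\,r ,
\end{equation}
first off \(D\) and then everywhere by continuity. In particular
\(\{\xi=0\}=\{r=0\}\).

\emph{An invariant neighbourhood.} By \eqref{eq:xi-small} and \eqref{eq:flow}, the curve
\(t\mapsto\gamma_{-t}(x)\), \(t\ge0\), has Euclidean speed at most
\(Ce^{-\delta t}r(x)^\delta\). On a small ball \(V\) about \(0\), the maps
\(\gamma_{-t}\) are therefore defined for all \(t\ge0\). They converge uniformly to a
holomorphic map \(p\) with
\[
  |x-p(x)|\le Cr(x)^\delta,\qquad r\circ p=0 .
\]
Since \(\xi\) vanishes at \(p(x)\), we have \(p\circ\gamma_\tau=\gamma_\tau\circ p=p\) for
small \(\tau\). For small \(\varepsilon\), the neighbourhood
\[
  V_\varepsilon=\{x\in V:\ |p(x)|<\varepsilon,\ r(x)<\varepsilon\}
\]
of \(0\) is relatively compact in \(V\). When \(\Re\tau\le0\), the flow preserves \(p\)
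and does not increase \(r\). It is thus defined on \(V_\varepsilon\) for all such \(\tau\),
and maps \(V_\varepsilon\) to itself.

\emph{Linearisation.} We use Cartan's averaging argument. Let \(L=d\xi(0)\). By the Cauchy
estimates, \(e^{\tau L}=d\gamma_\tau(0)\) is bounded for \(\Re\tau\le0\). So \(L\) is
diagonalisable, with real eigenvalues \(\lambda_i\ge0\), and we may take it diagonal. The
holomorphic maps
\[
  w_T=\frac1T\int_0^Te^{-\ii tL}\,\gamma_{\ii t}\,dt
\]
are uniformly bounded on \(V_\varepsilon\). They satisfy \(w_T(0)=0\),
\(dw_T(0)=\mathrm{Id}\), and \(w_T\circ\gamma_{\ii t}-e^{\ii tL}w_T=O(|t|/T)\) for real
\(t\). A subsequential limit as \(T\to\infty\) gives coordinates \(w\) in which
\[
  \xi=\sum_i\lambda_iw^i\partial_{w^i}.
\]
By \eqref{eq:flow}, \(r\) is a radius function with weights \(\lambda_i\). Formulas
\eqref{eq:main-cone} and \eqref{eq:main-cusp}, and the flatness assertions, follow from
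the local descriptions of \(r\) in Proposition~\ref{prop:radius}.

\emph{Case \textup{(a)}.} The map \(\gamma_{-t}\) multiplies lengths by \(e^{-t}\) for the
metric \(\ddb\,r^2\). This metric is comparable to \(g\), so it dominates a multiple of
\(g_{\Euc}\). Hence \(|d\gamma_{-t}(v)|_{\Euc}=O(e^{-t})\) for each tangent vector \(v\)
at a point off \(D\). Taking \(v=\partial_{w^i}\) gives \(\lambda_i\ge1\).

\emph{Case \textup{(b)}.} The measure \(|\log r|^{n+1}\omega^n\) is comparable to \(\mu\)
by \eqref{eq:volume}. It is a constant multiple of Lebesgue measure in the Siegel
coordinates, so the flow preserves it. The map \(\gamma_{-1}\) sends each small polydisc
about \(0\) injectively into itself and misses a nonempty open subset. Such a polydisc
must have infinite mass, so the pair is not klt.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If \(\sigma\ge0\), then \(\varphi\) is bounded and we are in case (a) of
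Proposition~\ref{prop:radius}. This proves (i). If \(\sigma=-1\) and the pair is lc at
\(0\), then Proposition~\ref{prop:no-poles} shows that Proposition~\ref{prop:radius}
applies. By Propositions~\ref{prop:radius} and~\ref{prop:euler}, case (a) gives a klt pair
and a cone point, while case (b) gives a pair that is lc but not klt, and a cusp. This
proves the forward implications in (ii) and (iii).

Conversely, suppose that \(g\) has a cone point or a cusp. Let \(\varphi'\) be the
potential in \eqref{eq:main-cone} or \eqref{eq:main-cusp}. In the first case \(\varphi'\)
is bounded. In the second, the subspace \(\{r=0\}\) lies in \(D\), and homogeneity gives
\(r\ge C^{-1}|s|^m\) for some \(m\). In both cases
\[
  -C-\log\bigl(1+\bigl|\log|s|\bigr|\bigr)\le\varphi'\le C .
\]
By Lemma~\ref{lem:extension}(ii) and Lemma~\ref{lem:potential}, the difference
\(\varphi-\varphi'\) is pluriharmonic across the smooth points of \(D\), and hence near
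\(0\). So all the \(\nu_E\) vanish over a small ball. We are in case (a) for a cone point
and in case (b) for a cusp, which gives the reverse implications.

Finally, at a cone point let \(s_{\min}\) be the part of lowest weight in the Taylor
series of \(s(w)\). It is a weighted homogeneous polynomial, because the weights are
positive. It is a limit of multiples of \(s((-t)\cdot w)\) as \(t\to\infty\), so it
vanishes on \(D\). Thus \(s_{\min}=fs\) with \(f\) holomorphic, and comparing terms of
lowest weight gives \(f(0)=1\).
\end{proof}

\subsection{The metric completion}

\begin{proof}[Proof of Corollary~\ref{cor:polyhedral}]
Let \(x\in M\). There is a radius function \(r\) centred at \(x\), by
Theorem~\ref{thm:main} if \(x\in D\) and by Bochner's theorem otherwise. Extend \(r\) and
\(D\) to \(\C^n\) by homogeneity. In flat coordinates \(r=|F|\), and the real flow of
\(\xi\) is radial dilation. So \(\ddb\,r^2\) is a Riemannian cone metric
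\(g_C=dr^2+r^2g_S\) on \(\C^n\setminus D\), and \(g\asymp g_C\) near \(x\).

Join two points \(y,y'\) of \(\{r<\varepsilon\}\setminus D\) by a path in this set. Moving
the path by \(\gamma_{-t}\) and letting \(t\to\infty\) shows that their \(g_C\)-distance
within the set is at most \(r(y)+r(y')\). The inclusion of \(M\setminus D\) in its
completion \(\widehat M\) therefore extends to a continuous map \(M\to\widehat M\). By
\eqref{eq:lower}, \(g\) dominates a smooth metric on \(M\), which gives a continuous map
\(\widehat M\to M\). By density the two maps are inverse to each other.

If \(\sigma=0\), then \(g=g_C\) near \(x\). A path that leaves \(\{r<2\varepsilon\}\) and
has its ends in \(\{r<\varepsilon\}\) has length greater than \(2\varepsilon\). So the
neighbourhood \(\{r<\varepsilon\}\) of \(x\) in \(\widehat M\) is isometric to a ball
about the tip of a Euclidean cone, with \(x\) going to the tip. Lebedeva--Petrunin
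\cite[Theorem~1.1]{LP15} prove that a compact length space with such a neighbourhood at
every point is polyhedral.
\end{proof}

\section{Two examples}\label{sec:examples}

\begin{example}[Angles slightly larger than \(2\pi\)]\label{ex:angles}
We use the metrics on symmetric squares from \cite[Section~2]{Pan09}. Let \(\Gamma\) be a
curve of genus two and let \(m\ge3\). By \cite{Tro86}, \(\Gamma\) has a flat metric with
\(m\) cone points \(p_j\) of angle \(2\pi(1+2/m)\). The product metric descends to
\(\operatorname{Sym}^2\Gamma\). It has cone angle \(\pi\) along the diagonal and
\(2\pi(1+2/m)\) along the curves \(p_j+\Gamma\).

The Abel--Jacobi map exhibits \(\operatorname{Sym}^2\Gamma\) as the blow-up of the Jacobian
at a point \(x\). The exceptional curve \(E\) is rational, so it is none of the curves
above. The image \(D\) of those curves is singular at \(x\), because the diagonal meets
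\(E\) in six points. We obtain a flat metric near \(x\) satisfying
Definition~\ref{def:cone}, with \(\beta_j\in\{\frac12,1+\frac2m\}\).

This metric has no continuous potential near \(x\). Indeed, near a general point of \(E\)
the metric on \(\operatorname{Sym}^2\Gamma\) is smooth. The pullback of a continuous
potential would be a smooth potential there, constant on \(E\), which is impossible. So
\eqref{eq:main-cone} fails at \(x\).
\end{example}

\begin{example}[Pairs that are not lc]\label{ex:nonlc}
This construction is known; compare \cite{CHL05,dBS19}. Let \(D\subset\C^2\) be a union of
lines through \(0\), and choose \(\beta_j\in(0,1)\) with
\(d=\frac12\sum(1-\beta_j)-1>0\). The pair is not lc at \(0\). By \cite{Tro91}, there is a
metric on \(\C P^1\), locally isometric to the disc \(X_{-1}\), with angles
\(2\pi\beta_j\) at the corresponding points. Its K\"ahler form has integral \(2\pi d\). So
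its pullback to \(\C^2\setminus\{0\}\) is \(\ddb\log r^2\), for a continuous function
\(r>0\) with \(r(tw)=|t|^dr(w)\).

Locally \(r^2=|\zeta|^2/(1-|Z|^2)\), where \(Z\) is a developing map on \(\C P^1\) and
\(\zeta\) is holomorphic, nowhere zero and homogeneous of degree \(d\). On
\(\{r<1\}\setminus D\), the form
\[
  \omega=\ddb\log\frac{r^2}{1-r^2}=-\ddb\log\bigl(1-|Z|^2-|\zeta|^2\bigr)
\]
is chsc with \(\sigma=-1\), and has cone angles \(2\pi\beta_j\) along the lines. Its
potential has a logarithmic pole at \(0\).
\end{example}

\begin{thebibliography}{CHL05}

\bibitem[BM97]{BM97}
E.~Bierstone and P.~Milman.
Canonical desingularization in characteristic zero by blowing up the maximum strata of a
local invariant. \emph{Invent. Math.}, 128:207--302, 1997.

\bibitem[Boc47]{Boc47}
S.~Bochner.
Curvature in Hermitian metric. \emph{Bull. Amer. Math. Soc.}, 53:179--195, 1947.

\bibitem[CHL05]{CHL05}
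W.~Couwenberg, G.~Heckman and E.~Looijenga.
Geometric structures on the complement of a projective arrangement.
\emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 101:69--161, 2005.

\bibitem[dB25]{dB25}
M.~de~Borbon.
Local classification of K\"ahler metrics with constant holomorphic sectional curvature.
\emph{Q. J. Math.}, 76(4):1387--1398, 2025.

\bibitem[dB26]{dB26}
M.~de~Borbon.
Local classification of chsc K\"ahler metrics with cone singularities.
arXiv:2609.11760, 2026.

\bibitem[dBP21]{dBP21}
M.~de~Borbon and D.~Panov.
Polyhedral K\"ahler cone metrics on \(\C^n\) singular at hyperplane arrangements.
arXiv:2106.13224, 2021.

\bibitem[dBP25]{dBP25}
M.~de~Borbon and D.~Panov.
Polyhedral K\"ahler metrics on \(\C P^n\). arXiv:2510.17447, 2025.

\bibitem[dBS18]{dBS19}
M.~de~Borbon and C.~Spotti.
Local models for conical K\"ahler--Einstein metrics. arXiv:1804.06815, 2018.

\bibitem[FSX19]{FSX19}
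Y.~Feng, Y.~Shi and B.~Xu.
Characterizing isolated singularities of conformal hyperbolic metrics.
arXiv:1906.07522, 2019.

\bibitem[GLX20]{GLX20}
S.~Gong, H.~Liu and B.~Xu.
Locally removable singularities for K\"ahler metrics with constant holomorphic sectional
curvature. \emph{Proc. Amer. Math. Soc.}, 148(5):2179--2191, 2020.

\bibitem[Gol99]{Gol99}
W.~Goldman.
\emph{Complex Hyperbolic Geometry}. Oxford University Press, 1999.

\bibitem[GR56]{GR56}
H.~Grauert and R.~Remmert.
Plurisubharmonische Funktionen in komplexen R\"aumen. \emph{Math. Z.}, 65:175--194, 1956.

\bibitem[Har74]{Har74}
R.~Harvey.
Removable singularities for positive currents. \emph{Amer. J. Math.}, 96:67--78, 1974.

\bibitem[JL26]{JL26}
T.~Jiang and J.~Li.
Orbifold uniformization of complex algebraic variety via polystable parabolic Higgs
bundle. arXiv:2606.06778, 2026.

\bibitem[LP15]{LP15}
N.~Lebedeva and A.~Petrunin.
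Local characterization of polyhedral spaces. \emph{Geom. Dedicata}, 179:161--168, 2015.

\bibitem[Pan09]{Pan09}
D.~Panov.
Polyhedral K\"ahler manifolds. \emph{Geom. Topol.}, 13:2205--2252, 2009.

\bibitem[She21]{She21}
D.~Shen.
K\"ahler cone-manifolds arising from a projective arrangement. arXiv:2111.13107, 2021.

\bibitem[Tro86]{Tro86}
M.~Troyanov.
Les surfaces euclidiennes \`a singularit\'es coniques.
\emph{Enseign. Math.}, 32:79--94, 1986.

\bibitem[Tro91]{Tro91}
M.~Troyanov.
Prescribing curvature on compact surfaces with conical singularities.
\emph{Trans. Amer. Math. Soc.}, 324:793--821, 1991.

\end{thebibliography}

\end{document}
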